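# Deterministic Distributed Ruling Sets of Constant Radius in Logarithmic Time in the CONGEST Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic CONGEST algorithm that computes an 8-ruling set of any $n$-node graph in $O(\log n)$ rounds. For this running time, the best known domination distance was essentially the $O(\log n)$ obtained by Awerbuch, Goldberg, Luby, and Plotkin in 1989. With unbounded messages and $\log n\cdot\operatorname{poly}\log\log n$ rounds, it was $O(\log\log n)$. By a known lower bound, our running time is optimal up to a factor $O(\log\log n)$, even in the LOCAL model.

## 1 Introduction & Related Work

A *$\beta$-ruling set* of a graph $G=(V,E)$ is an independent set $I\subseteq V$ such that every node is within distance $\beta$ of $I$. For $\beta=1$, this is a maximal independent set (MIS). Ruling sets were introduced by Awerbuch, Goldberg, Luby, and Plotkin [AGLP89] to construct network decompositions. They have since become a standard form of distributed symmetry breaking and are used, for example, in graph shattering [BEPS16, Gha16].

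With randomization, even an MIS can be found in $O(\log n)$ rounds with small messages [Lub86, ABI86]. Larger values of $\beta$ permit faster algorithms [KP12, Gha16], down to $O(\log\log n)$ rounds for $\beta=O(\log\log n)$ [GV07, SEW13].

The known deterministic algorithms are either slower or have a growing domination distance. The algorithm of [AGLP89] takes $O(\log n)$ rounds in the CONGEST model and achieves $\beta=O(\log n)$. Ghaffari and Grunau [GG24] reduced the distance to $\beta=O(\log\log n)$, using $\tilde O(\log n)$ rounds of the LOCAL model. Here $\tilde O$ hides $\operatorname{poly}\log\log n$ factors.

For constant $\beta$, there are algorithms whose running time is polynomial in the maximum degree $\Delta$ [SEW13, Mau21]. As a function of $n$, the best bounds known to us come from computing an MIS. In CONGEST, this takes $O(\log^2\Delta\cdot\log\log\Delta\cdot\log n)=\tilde O(\log^3n)$ rounds [FGG+23]. In LOCAL, it takes $\tilde O(\log^2n)$ rounds [GG23], and [GG24] states a bound of $\tilde O(\log^{5/3}n)$.

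Balliu, Brandt, and Olivetti [BBO20] proved a polylogarithmic lower bound for deterministic ruling sets and asked how many logarithmic factors are really needed. The lower bound was later raised to $\Omega(\log n/\log\log n)$ for every constant $\beta$, even in the LOCAL model [BBKO22]. It remained open whether any constant domination distance can be achieved deterministically in logarithmic time. The case $\beta=2$ of this question appears in [BLMU26] as an obstacle to faster randomized algorithms.

### 1.1 Contributions

We show that a constant domination distance can be achieved in logarithmic time, even with small messages.

**Theorem 1.1.** *There is a deterministic CONGEST algorithm that computes an 8-ruling set of any $n$-node graph in $O(\log n)$ rounds.*

This keeps the model and the running time of [AGLP89] and makes the domination distance constant. It improves on the ruling set algorithm of [GG24] in distance, time, and message size. Together with [BBKO22], it answers the question of [BBO20] for every constant $\beta\ge8$.

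**Corollary 1.2.** *For every constant $\beta\ge 8$, the deterministic complexity of computing a $\beta$-ruling set is $\Omega(\log n/\log\log n)$ and $O(\log n)$, in both LOCAL and CONGEST.*

Applications often need more separation between the selected nodes. Simulating the algorithm on the power graph $G^k$ gives the following.

**Corollary 1.3.** *For every $k\ge1$, there is a deterministic $O(k\log n)$-round LOCAL algorithm that selects nodes at pairwise distance more than $k$ such that every node is within distance $8k$ of a selected node.*

### 1.2 Our Ruling Set Algorithm in a Nutshell

**Rounding with a polynomial loss.** Our basic operation is *thinning*. Given a node set that induces maximum degree at most $D$, it finds a subset that induces maximum degree at most $D^\varepsilon$ and dominates all but a $D^{-\Omega(1)}$ fraction of the set. It takes $O(\log D)$ rounds when $D\ge\log n$. Deterministic sampling with this kind of polynomial loss, and its use for ruling sets, are due to [GG24] in the LOCAL model.

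We implement thinning by gradually rounding fractional values. As in the CONGEST rounding of covering constraints in [DKM19], coins are fixed one color class at a time, based on values reported by the constraint nodes. As in [GK21, FGG+23], the coloring only needs to have a small weighted defect. Computing it anew in each step would take more than constant time. We instead maintain a hierarchy of colorings and refresh the $j$-th one every $2^j$ steps. A step then costs $O(1)$ rounds on average.

**Why is repeated thinning not enough?** Reaching a small degree takes about $\log\log n$ thinning operations, and each adds a hop to the domination distance. We therefore restore the distance after every operation. We keep the nodes in clusters of radius 2. Thinning the centers merges these into clusters of radius 3, which we then try to split into few clusters of radius 2 with new centers. The split uses a short random seed that is fixed inside the cluster. A related use of centers to decrease the domination distance appears in [FGH+26, Lemma 2.1], for randomized LOCAL algorithms on graphs of bounded local independence.

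**Obstacles to splitting provide slack.** The new centers can have a large induced degree for two reasons: some node touches many clusters, or some cluster cannot be split into few parts. In the first case, that node has many nearby centers, and these have few conflicts. In the second case, the cluster contains a set of which no node sees more than a tiny fraction. In both cases there is enough slack for lossy rounding to produce an independent set directly, and the affected nodes drop out of the process.

**Pipelining.** Repeating a thinning operation until it has served everybody takes $O(\log n)$ rounds. To avoid paying this $\log\log n$ times, we let clusters advance as soon as they are served. The backlog at each level decays exponentially, and the delays between levels sum to $O(\log n)$.

### 1.3 Outline

Section 2 defines the model and the communication primitives for clusters. Section 3.1 proves a general rounding lemma, and Section 3.2 applies it to three selection problems. Section 3.3 shows how to split clusters. Section 3.4 combines these tools to prove Theorem 1.1. Section 4 lists open questions.

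## 2 Model & Notation

**The LOCAL and CONGEST models.** The network is an undirected graph $G=(V,E)$ on $n$ nodes. The nodes have distinct $O(\log n)$-bit identifiers and know $n$; a polynomial upper bound can be used in its place. In each synchronous round, a node may send one message to each neighbor. Messages are unbounded in LOCAL and have $O(\log n)$ bits in CONGEST. We assume that $n$ exceeds a sufficiently large constant, since smaller networks can be solved by brute force in $O(1)$ rounds.

**Notation.** Logarithms have base 2. We write $N[v]$ for the closed neighborhood of $v$ and $N[S]=\bigcup_{v\in S}N[v]$. The *induced degree* of $S$ is the maximum degree of $G[S]$. A real number is *moderate* if it is zero or its absolute value lies between $n^{-O(1)}$ and $n^{O(1)}$.

**Definition 2.1 (Cluster).** A *cluster* is a set $C\subseteq V$ with a designated *center* in $C$. Let $G_C$ be the graph on $N[C]$ formed by the edges that have an endpoint in $C$. The *radius* of $C$ is the largest distance in $G_C$ from the center to a node of $C$. A *family* is a set $\mathcal C$ of pairwise disjoint clusters of radius at most 3. For $z\in V$, let $\Gamma(z)=\{C\in\mathcal C: z\in N[C]\}$.

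In a family, every edge lies in at most two of the graphs $G_C$. Hence, in $O(1)$ rounds, all clusters can build BFS trees of their graphs $G_C$, rooted at the centers and of depth at most 4. During this setup, each node of $N[C]$ learns the identifier of the center and which of its neighbors belong to $C$.

We call a procedure *low-bandwidth* if, after the setup, it communicates only along these trees and sends $O(\sqrt{\log n}\log\log n)$ bits per tree edge and round.

Part (b) of the next lemma is a multiway version of the usual method of fixing a seed over a BFS tree [CPS17].

**Lemma 2.2 (Aggregation).** *There are deterministic low-bandwidth procedures that perform the following tasks in all clusters $C$ of a family simultaneously.*

*(a) Let $\eta>0$ be a constant. Consider up to $\lceil\sqrt{\log n}\rceil$ sums, to each of which every node of $N[C]$ contributes a nonnegative moderate number. In $O(1)$ rounds, the center learns, for each sum $g$, a value in $[g,(1+\eta)g]$.*

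*(b) Let $\Omega$ be a commonly known ordered set of size $n^{O(1)}$, and put $r=1+\log|\Omega|/\log\log n$. Suppose that each $z\in N[C]$ holds a function $f_z$ on $\Omega$ with nonnegative moderate values, and let $f=\sum_zf_z$. In $O(r)$ rounds, all nodes of $N[C]$ learn an element $s\in\Omega$ such that $f(s)$ is at most $4^r$ times the average of $f$.*

*Proof.* For (a), perform a convergecast in which every nonzero partial sum is rounded up to a power of $(1+\eta)^{1/4}$ before it is sent. The exponent takes $O(\log\log n)$ bits, and each contribution passes through at most four roundings.

For (b), start with the interval $\Omega$. Split the current interval as evenly as possible into $\lceil\sqrt{\log n}\rceil$ parts, or into singletons if it is shorter than that. Use (a) to estimate the sum of $f$ over each part within a factor 2. The center broadcasts the index of the part that minimizes the estimate divided by the size. The average of $f$ over the current interval at most doubles in each iteration. After at most $2r$ iterations, one element remains. ∎

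## 3 Ruling Set Computation

### 3.1 Abstract Rounding

**The rounding process.** Fix a family $\mathcal C$. In each of $T$ steps, every cluster $C$ chooses a sign $\sigma_C^t\in\{-1,1\}$ and announces it to $N[C]$. We want to control a potential that would barely grow in expectation if the signs were random.

**Definition 3.1 (Term).** A *$(K,\delta)$-term* held by a node $z$ is a sequence $\varphi^0,\dots,\varphi^T$ of nonnegative numbers, where $\varphi^t$ is a function of the first $t$ signs of the clusters in $\Gamma(z)$. From these signs, $z$ can compute moderate numbers $a^t_\varphi(C)$, $b^t_\varphi(C,C')$, and $w^t_\varphi(C,C')$, indexed by the clusters and the unordered pairs of distinct clusters in $\Gamma(z)$. For every choice of signs, they satisfy:

- **(T1)** $\varphi^{t+1}\le(1+\delta)\varphi^t+\sum_Ca^t_\varphi(C)\sigma_C^{t+1}+\sum_{\{C,C'\}}b^t_\varphi(C,C')\sigma_C^{t+1}\sigma_{C'}^{t+1}$.
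- **(T2)** $|b^t_\varphi(C,C')|\le w^t_\varphi(C,C')$, and $\sum_C|a^t_\varphi(C)|+\sum_{\{C,C'\}}w^t_\varphi(C,C')\le K\varphi^t$.
- **(T3)** $w^{t+1}_\varphi(C,C')\le Kw^t_\varphi(C,C')$.

A *potential* $\Phi^t$ is a sum of $n^{O(1)}$ terms.

The simplest example is a *product term*
$$\varphi^t=\varphi^0\prod_{s\le t}(1+\theta_s\sigma_C^s)\prod_{s\le t}(1+\theta'_s\sigma_{C'}^s).$$
Here $C\ne C'$, the number $\varphi^0\ge0$ is moderate, and the $\theta_s,\theta'_s$ come from a fixed finite subset of $[-1,1]$. The second product may be absent. If $T=O(\log n)$, expanding one step and setting $w^t_\varphi(C,C')=\varphi^t$ shows that this is a $(K,\delta)$-term for all $K\ge4$ and $\delta\ge0$.

**Lemma 3.2 (Rounding Lemma).** *Let $K\ge1$ and $\delta>0$ be constants, let $T=O(\log n)$, and let $\Phi$ be a potential of $(K,\delta)$-terms. There is a deterministic low-bandwidth procedure that, in $O(T+\log\log n)$ rounds, chooses signs with $\Phi^T\le(1+3\delta)^T\Phi^0$.*

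*Proof.* Put $P_t=(1+3\delta)^t\Phi^0$. We maintain $\Phi^t\le P_t$. Let $w^t(C,C')=\sum_\varphi w^t_\varphi(C,C')$. By (T2), the total $w^t$-weight of all pairs is at most $KP_t$.

**Recoloring.** We use a weighted form of the polynomial color reduction of [Lin92, Kuh09, KS18]. Suppose that $\chi$ colors $\mathcal C$ with at most $q^k$ colors, where $q\le2\log^4n$ is prime, and that each node $z$ knows the colors in $\Gamma(z)$. View $\chi(C)$ as a polynomial $p_C$ of degree less than $k$ over $\mathbb F_q$. For $s\in\mathbb F_q$, define
$$f_C(s)=\sum_{C':\ p_{C'}\ne p_C,\ p_{C'}(s)=p_C(s)}w^t(C,C').$$
Each node of $N[C]$ knows the contribution of its own terms to $f_C$. Distinct polynomials agree in fewer than $k$ points, so the average of $f_C$ is at most $(k/q)\sum_{C'}w^t(C,C')$.

By Lemma 2.2(b), in $O(1)$ rounds $C$ finds a point $s_C$ at which $f_C$ is at most an absolute constant times its average. The new color of $C$ is $(s_C,p_C(s_C))$, which all nodes of $N[C]$ can compute. There are $q^2$ new colors. Every pair that is monochromatic now, but was not under $\chi$, is counted in $\sum_Cf_C(s_C)$. These *newly monochromatic* pairs therefore have total $w^t$-weight
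$$O(Kk/q)\cdot P_t.\tag{1}$$

**The hierarchy of colorings.** Let $Q\ge4$ be a large integer constant, and let $m$ be minimal with $Q^{2^m}\ge\log^2n$. For $0\le j\le m$, fix a prime $q_j\in[Q^{2^j},2Q^{2^j}]$. Since $n$ is large, $m\ge1$ and $q_j\le2\log^4n$.

Let $\chi_{m+1}$ color each cluster by the identifier of its center. At each time $t\in\{0,\dots,T-1\}$, before choosing the next signs, go through $j=m,\dots,0$. If $2^j$ divides $t$, recompute $\chi_j$ from $\chi_{j+1}$ using the prime $q_j$ and the weights $w^t$. The total number of recolorings is $\sum_j\lceil T/2^j\rceil\le2T+m+1$.

For $j<m$, we can take $k=5$, because $q_{j+1}^2\le q_j^5$. For $j=m$, we can take $k=O(\log n)$, and we have $q_m\ge Q^{2^{m-1}}\log n$. In both cases, $k/q_j=O(Q^{-2^{j-1}})$, with a hidden constant that does not depend on $Q$.

**Claim.** *If $Q$ is large enough, then after the recolorings at time $t$, the pairs that are monochromatic under $\chi_0$ have total $w^t$-weight at most $\delta P_t$.*

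For such a pair, let $j\le m$ be the largest index for which it is monochromatic under the current $\chi_j$. Whenever $\chi_{j+1}$ is recomputed, so is $\chi_j$. Hence the pair was newly monochromatic at the last recomputation of $\chi_j$, which took place fewer than $2^j$ steps ago. By (T3), its weight has since grown by a factor of at most $K^{2^j}$. By (1) and the monotonicity of $P_t$, the total weight is at most
$$O(K)\sum_{j\ge0}\big(K/\sqrt Q\big)^{2^j}P_t\le\delta P_t$$
for large $Q$. This proves the claim.

**Choosing the signs.** Process the $q_0^2=O(1)$ colors of $\chi_0$ in increasing order. When the color of $C$ is processed, consider the numbers $a^t_\varphi(C)$ and $b^t_\varphi(C,C')\sigma^{t+1}_{C'}$, over all terms $\varphi$ and all $C'$ of smaller color. Let $g^+$ be the sum of the positive ones, and let $g^-$ be the sum of the absolute values of the negative ones.

The center estimates $g^+$ and $g^-$ by Lemma 2.2(a) with $\eta=\delta/K$. It announces $\sigma_C^{t+1}=-1$ if the estimate of $g^+$ is at least that of $g^-$, and $\sigma_C^{t+1}=1$ otherwise. In either case,
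$$\sigma_C^{t+1}(g^+-g^-)\le\eta(g^++g^-).$$

Sum this inequality over all clusters. Each linear summand of (T1) occurs exactly once, and so does each summand of a bichromatic pair. By (T2), their total is at most $\eta K\Phi^t=\delta\Phi^t$. By the claim, the monochromatic pairs contribute at most $\delta P_t$. Thus $\Phi^{t+1}\le(1+2\delta)\Phi^t+\delta P_t\le P_{t+1}$. Choosing the signs takes $O(1)$ rounds per step. ∎

### 3.2 Sampling via Rounding

We first use the rounding lemma to hit many sets of size $d$ while reducing the induced degree by almost a factor $d$. In the proof, a negative sign makes the value of a cluster small but not zero. A constraint can therefore survive some steps in which all of its clusters receive a negative sign.

**Lemma 3.3 (Deterministic Sampling).** *For every constant $\varepsilon\in(0,1)$, there are constants $\gamma>0$ and $d_*$ with the following property. Suppose that we are given*

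- *a family $\mathcal C$ whose centers have induced degree at most $D$, where $1\le D\le n$,*
- *an integer $d$ with $d_*\le d\le n$, and*
- *a set $Z\subseteq V$ in which each node $z$ holds a set $A_z\subseteq\Gamma(z)$ of exactly $d$ clusters.*

*Then a deterministic low-bandwidth procedure computes, in $O(\log d+\log\log n)$ rounds, a subfamily $\mathcal S$ whose centers have induced degree at most $D/d^{1-\varepsilon}$, such that $A_z\cap\mathcal S=\emptyset$ for at most $d^{-\gamma}|Z|$ nodes $z\in Z$.*

*Proof.* Set
$$\gamma=\varepsilon/21,\qquad\delta=\gamma/6,\qquad T=\lfloor(1-4\gamma)\log d\rfloor,\qquad B=d^{1-3\gamma}.$$
For $\theta\in(0,1)$, let
$$\lambda=\frac{\sqrt{1+\theta}+\sqrt{1-\theta}}2,\qquad\theta'=\frac{\sqrt{1+\theta}-\sqrt{1-\theta}}{2\lambda}.$$
Then $\sqrt{1+\theta\sigma}=\lambda(1+\theta'\sigma)$ for $\sigma=\pm1$. As $\theta\to1$, we have $\lambda^2\to1/2$. Fix a constant $\theta<1$ with $\lambda^2\le2^{-(1-\gamma)}$. This gives
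$$\lambda^{2T}\le2d^{-1+5\gamma}.\tag{2}$$

**The potential.** After $t$ steps, let
$$x_C=\prod_{s\le t}(1+\theta\sigma_C^s),\qquad y_C=\prod_{s\le t}(1+\theta'\sigma_C^s),\qquad X_z=\sum_{C\in A_z}x_C.$$
Note that $\sqrt{x_C}=\lambda^ty_C$. Let $\operatorname{load}(C)$ be the sum of $x_{C'}$ over the clusters $C'$ whose center is adjacent to the center of $C$.

By Lemma 2.2(a), the center of $C$ obtains a number $\omega_C$ that lies between $|\{z:C\in A_z\}|$ and twice this value. We use the potential
$$\Phi=\sum_{z\in Z}\frac d{X_z+B}+\sum_{z\in Z}\sum_{C\in A_z}\frac{y_C}d+\sum_{C\in\mathcal C}\frac{\omega_C\,x_C\operatorname{load}(C)}{dD}.$$
Initially, $\Phi^0\le4|Z|$. The second sum consists of product terms held by the nodes $z$. The third consists of product terms held by the centers.

It remains to check that $\varphi=d/Y$, with $Y=X_z+B$, is a term held by $z$. The next step multiplies $Y$ by $1+\xi$, where
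$$\xi=\frac\theta Y\sum_{C\in A_z}x_C\sigma_C^{t+1}\qquad\text{and}\qquad|\xi|\le\theta.$$
Since $1/(1+\xi)=1-\xi+\xi^2/(1+\xi)$, we obtain
$$\varphi^{t+1}\le\varphi^t\Big(1-\xi+\frac{\xi^2}{1-\theta}\Big).$$
As $x_C\le2^T$, the diagonal part of $\xi^2$ is at most $2^TX_z/Y^2\le2^T/B\le d^{-\gamma}$. For large $d$, this is at most $\delta(1-\theta)$. Thus (T1) holds, and the quadratic coefficients are bounded by
$$w^t_\varphi(C,C')=\frac{2d\,x_Cx_{C'}}{(1-\theta)Y^3}\qquad(C,C'\in A_z).$$
These weights sum to at most $\varphi^t/(1-\theta)$. The absolute values of the linear coefficients sum to at most $\varphi^t$. In one step, each $x_C$ at most doubles, and $Y$ is multiplied by at least $1-\theta$. Hence (T2) and (T3) hold with $K=4/(1-\theta)^3$. All coefficients are moderate because $T=O(\log n)$.

Lemma 3.2 now gives signs with $\Phi^T\le4e^{3\delta T}|Z|\le d^\gamma|Z|$, for large $d$.

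**The sample.** Call a cluster *weak* if its final value satisfies $x_C<d^{1-16\gamma}$. Call it *overloaded* if $\operatorname{load}(C)>Dd^{5\gamma}$. Let $\mathcal S$ consist of the clusters that are neither. Their centers have induced degree at most $Dd^{5\gamma}/d^{1-16\gamma}=D/d^{1-\varepsilon}$.

By Markov's inequality, all but $d^{-\gamma}|Z|$ nodes $z\in Z$ satisfy
$$\frac d{X_z+B}+\frac1d\sum_{C\in A_z}y_C+\frac1{dD}\sum_{C\in A_z}x_C\operatorname{load}(C)\le d^{2\gamma}.$$
Fix such a node. The first summand gives $X_z\ge d^{1-2\gamma}-d^{1-3\gamma}$. By the third, the overloaded clusters contribute at most $d^{1-3\gamma}$ to $X_z$. By the second summand and (2), the weak clusters contribute at most
$$d^{1/2-8\gamma}\sum_{C\in A_z}\sqrt{x_C}\le d^{1/2-8\gamma}\lambda^Td^{1+2\gamma}\le\sqrt2\,d^{1-3.5\gamma}.$$
For large $d$, these two contributions together are smaller than $X_z$. So $A_z$ contains a cluster of $\mathcal S$. ∎

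Thinning follows by sampling at decreasing degree thresholds, as in the randomized sparsification of [KP12].

**Lemma 3.4 (Deterministic Thinning).** *For every constant $\varepsilon\in(0,1)$, there is a constant $\kappa>0$ with the following property. Let $S\subseteq V$ have induced degree at most $D$, where $\log n\le D\le n$. In $O(\log D)$ rounds, using only edges incident to $S$, one can deterministically compute a set $S'\subseteq S$ of induced degree at most $D^\varepsilon$ with $|S\setminus N[S']|\le D^{-\kappa}|S|$.*

*Proof.* Let $k=\lceil2/\varepsilon\rceil$, $\Delta_j=D^{1-j/k}$, and $R_0=S$. We maintain that $R_j$ has induced degree at most $\Delta_j$.

For $j=1,\dots,k-1$, put $d=\lceil\Delta_j\rceil$. Let $Z_j$ be the set of nodes of $R_{j-1}$ with at least $d$ neighbors in $R_{j-1}$. Each of them chooses $d$ such neighbors as its set $A_z$. Apply Lemma 3.3 with parameter $1/k$ to the singleton clusters of $R_{j-1}$. We obtain a set $S_j$ of induced degree at most
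$$\Delta_{j-1}/\Delta_j^{1-1/k}\le D^{2/k}\le D^\varepsilon.$$
Set $R_j=R_{j-1}\setminus(Z_j\cup N[S_j])$. Its induced degree is at most $d-1\le\Delta_j$.

Let $S'=S_1\cup\dots\cup S_{k-1}\cup R_{k-1}$. There are no edges between different sets in this union, so $S'$ has induced degree at most $D^\varepsilon$. Every node of $S\setminus N[S']$ belongs to some $Z_j$ and has no neighbor in $S_j$. There are at most $kD^{-\gamma/k}|S|$ such nodes, where $\gamma$ is the constant of Lemma 3.3. Thus $\kappa=\gamma/(2k)$ suffices. ∎

Our last application selects one node from a list in each cluster. Lists may contain repetitions, and entries are counted with multiplicity.

**Lemma 3.5 (Deterministic Transversal).** *Let $c_0\ge1$ be a constant, let $\log n\le d\le n$, and let $M\le d^{c_0}$ be a power of two. Suppose that each cluster of a family $\mathcal C$ has a list of $M$ of its nodes, and that every node knows which entries lie in its closed neighborhood. Suppose also that each listed node is adjacent to at most $M/d^2$ entries of the other lists in total. Then, in $O(\log d)$ rounds, a deterministic low-bandwidth procedure finds an independent set that meets all but at most $|\mathcal C|/d$ of the clusters.*

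*Proof.* Let $T=\log M$, and index each list by $u\in\{-1,1\}^T$. After $t$ steps, put $x_{C,u}=\prod_{s\le t}(1+u_s\sigma_C^s)$. For every ordered pair of adjacent entries $(C,u)$ and $(C',u')$ with $C\ne C'$, the first node holds the product term $x_{C,u}x_{C',u'}/M^2$. Then $\Phi^0\le|\mathcal C|/d^2$.

Lemma 3.2 with $\delta=1/(6c_0)$ gives $\Phi^T\le e^{3\delta T}\Phi^0\le|\mathcal C|/d$. Each cluster chooses the entry indexed by its sequence of signs. This entry has $x_{C,u}=M$, and all its other entries have value zero. Hence $\Phi^T$ is the number of ordered pairs of adjacent chosen nodes. We output the chosen nodes that have no chosen neighbor. ∎

### 3.3 Splitting via Short Seeds

To split a cluster, we need a sample that is accurate for every neighborhood at once. We obtain it from an extractor. A function $E:\{0,1\}^s\times\{0,1\}^T\to\{0,1\}^m$ is a *$(k,\eta)$-extractor* if $E(X,Y)$ is within total variation distance $\eta$ of uniform whenever $X$ has min-entropy at least $k$ and $Y$ is uniform and independent of $X$.

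**Theorem 3.6 ([GUV09, Theorem 1.5]).** *For all positive integers $k\le s$ and all $\eta>0$, there is an explicit $(k,\eta)$-extractor with $T=O(\log s+\log(1/\eta))$ and $m\ge k/2$.*

We use the standard consequence that an extractor is a sampler [Zuc97]. For every $A\subseteq\{0,1\}^m$, fewer than $2^{k+1}$ strings $x$ satisfy
$$\Big|\Pr_y[E(x,y)\in A]-|A|/2^m\Big|>\eta.\tag{3}$$
Indeed, otherwise $2^k$ of them would deviate in the same direction, and the uniform distribution on those would violate the extractor property.

**Lemma 3.7 (Splitting Lemma).** *There is an absolute constant $c_0\ge1$ with the following property. Let $\log n\le d\le n$, and suppose that every cluster $C$ of a family has a marked subset $U\subseteq C$. In $O(\log n/\log\log n)$ CONGEST rounds, using only the edges of $G_C$, each cluster deterministically computes one of the following.*

*(a) A partition of $U$ into at most $d^{c_0}$ clusters of radius at most 2.*

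*(b) A list of $M$ nodes of $U$ such that every closed neighborhood in $G$ contains at most $2M/d^4$ entries. Here $M\le d^{c_0}$ is a power of two that depends only on $n$ and $d$, and every node knows which entries lie in its closed neighborhood.*

*Proof.* We first peel off dense parts of $U$, in a way that resembles successive sampling for clustering [MP04]. We then sample from all the resulting sets with a single seed.

**Peeling.** Start with $U_0=U$. Given $U_t\ne\emptyset$, number its nodes $0,\dots,|U_t|-1$ and broadcast $|U_t|$. Using subtree sizes, this takes $O(1)$ rounds. Every node of $U_t$ tells its number to its neighbors. A node $z$ is a *hub of $U_t$* if
$$|N[z]\cap U_t|\ge|U_t|/d^5.$$
Obtain $U_{t+1}$ from $U_t$ by removing the closed neighborhoods of all these hubs.

If $|U_{t+1}|>|U_t|/d$, number the nodes of $U_{t+1}$ in the same way, stop, and call the cluster *spread*. If we reach an empty set, stop and call the cluster *compact*. One of these happens within $\log_dn+2=O(\log n/\log\log n)$ iterations.

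**Fixing the seed.** Apply Theorem 3.6 with
$$m=7\lceil\log n\rceil,\qquad k=2m,\qquad s=k+1+3\lceil\log n\rceil,\qquad\eta=d^{-5}/4,$$
and truncate the output to $m$ bits. Since $d\ge\log n$, we have $M:=2^T=d^{O(1)}$. Choose $c_0$ such that $(\log n+3)M\le d^{c_0}$.

A seed $x\in\{0,1\}^s$ defines a list of length $M$ in every numbered set $U_t$. Its entry $y$ is the node with number $E(x,y)\bmod|U_t|$. Call $x$ *bad for $(z,t)$* if the fraction of these entries that lie in $N[z]$ differs from $|N[z]\cap U_t|/|U_t|$ by more than $d^{-5}/2$. Reduction modulo $|U_t|$ changes a density by at most $n/2^m\le\eta$. By (3), at most an $n^{-3}$ fraction of the seeds is bad for a given pair $(z,t)$.

Each $z\in N[C]$ can compute the number $f_z(x)$ of indices $t$ for which $x$ is bad for $(z,t)$. The average of $\sum_zf_z$ is at most $n(\log n+3)n^{-3}\le1/n$. In $O(\log n/\log\log n)$ rounds, Lemma 2.2(b) finds a seed with
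$$\sum_zf_z(x)\le2^{O(\log n/\log\log n)}/n<1.$$
The left-hand side is an integer, so this seed is bad for no pair. Every node of $N[C]$ learns the seed, and thus the entries in its closed neighborhood.

**Compact clusters.** Let $W$ be the set of nodes that occur in any of the lists. Then $|W|\le d^{c_0}$. Each node of $W$ becomes the center of a new cluster.

A hub of $U_t$ has at least a $d^{-5}/2$ fraction of the list of $U_t$ in its closed neighborhood. In particular, its closed neighborhood contains a node of $W$. Each $u\in U\setminus W$ lies in $N[z]$ for some hub $z$. It asks one such hub for a node $w\in W\cap N[z]$ and joins the cluster of $w$. Every edge of the walk $u,z,w$ has an endpoint in this new cluster. The radius is therefore at most 2, and we obtain (a).

**Spread clusters.** Let $U_{t+1}$ be the last numbered set. A hub of $U_t$ has no node of $U_{t+1}$ in its closed neighborhood. Any other node has fewer than $|U_t|/d^5<|U_{t+1}|/d^4$. Hence every closed neighborhood contains at most a fraction $d^{-4}+d^{-5}/2\le2d^{-4}$ of the list of $U_{t+1}$. This list gives (b). ∎

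### 3.4 Proof of Theorem 1.1

Let $c_0$ be the constant of Lemma 3.7, and set
$$\mu=\frac1{4(c_0+3)},\qquad D_i=n^{2^{-i}},\qquad d_i=\lceil D_i^\mu\rceil.$$
Let $h$ be the least index with $D_h^\mu<\log n$. For large $n$, we have $h\ge1$ and $D_h=\sqrt{D_{h-1}}\ge\log n$. In particular, $2^h\le\log n$. For $i<h$, we have $\log n\le d_i\le D_i^{2\mu}$.

The algorithm has three parts.

- **Part I** repeatedly merges and splits clusters, on levels $0,\dots,h$.
- **Part II** computes $O(\log^2n)$ independent sets such that every node is within distance 6 of their union.
- **Part III** combines these sets into one independent set, at the cost of two more hops.

#### Part I: Merging and splitting

Each level processes clusters of radius at most 2, which we call *pieces*. At time 0, every node forms a piece of level 0. All levels run concurrently.

Level $i$ performs consecutive *attempts*, each lasting $\tau_i=\lceil c_1\log D_i\rceil$ rounds for a sufficiently large constant $c_1$. An attempt starts at every multiple of $\tau_i$ in $[0,t_i]$, where the deadline $t_i$ is defined below.

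**Merging.** Let $S$ be the set of centers of the level-$i$ pieces that are waiting when the attempt starts. Apply Lemma 3.4 with $D=D_i$ and $\varepsilon=\mu/3$ to obtain $S'$. Every center in $N[S']$ chooses a node of $S'$ in its closed neighborhood, choosing itself if possible. The pieces that choose the same node are merged into one cluster centered at that node. This cluster has radius at most 3.

The merged pieces are *consumed* at the end of the attempt, and the resulting family is called a *batch*. At most a $D_i^{-\kappa}$ fraction of the participating pieces remains waiting.

**Splitting.** On level $h$, nothing more happens in Part I. For a batch on a level $i<h$, call a node $z\in V$ *crowded* if $z\in N[C]$ for at least $d_i$ clusters $C$ of the batch. This definition also applies to nodes outside the batch. Let $Z$ be the set of crowded nodes.

Every cluster $C$ of the batch runs Lemma 3.7 with $d=d_i$ and $U=C\setminus N[Z]$. In case (a), the resulting clusters become pieces of level $i+1$. In case (b), the cluster keeps its list for Part II. Splitting runs alongside the subsequent attempts. We pad it so that the new pieces are created exactly $\ell=O(\log n/\log\log n)$ rounds after the batch.

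At any time, a node belongs to at most one waiting piece or cluster that is being split. Each procedure uses only edges incident to its own pieces or clusters. Thus at most two procedures use an edge at a time, and Part I runs in CONGEST. Moreover, every node enters each level at most once. The pieces of one level are therefore disjoint, and so are the clusters of all its batches.

**Deadlines.** Put $c=4c_1/\kappa$, and define
$$s_0=c\log n,\qquad t_i=s_i+c+2\tau_i,\qquad s_{i+1}=t_i+\ell+c\log D_i.$$
We have $\sum_i\log D_i\le2\log n$ and $h\ell=O(\log n)$. Hence $t_h=O(\log n)$, and Part I takes $O(\log n)$ rounds. Level $i$ has $O(\log n/\log D_i)=O(2^i)$ batches, so there are $O(\log n)$ batches in total.

The first claim shows that every call of Lemma 3.4 is valid.

**Claim 3.8.** *The centers of all pieces ever created on level $i$ have induced degree at most $D_i$.*

*Proof.* This is trivial for $i=0$. Fix a node $v$ and a batch on a level $i<h$. The new centers created by this batch lie outside $N[Z]$. If $v$ is adjacent to one of them, then $v$ is not crowded for this batch. It is then adjacent to fewer than $d_i$ clusters of the batch, each of which creates at most $d_i^{c_0}$ centers. There are at most $\log^2n\le d_i^2$ batches. Hence the number of level-$(i+1)$ centers adjacent to $v$ is at most
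$$d_i^{c_0+3}\le D_i^{2\mu(c_0+3)}=D_{i+1}.\qquad\blacksquare$$

The second claim shows that the deadlines are late enough.

**Claim 3.9.** *Every piece is consumed.*

*Proof.* Among all pieces ever created on level $i$, let $A_i(t)$ count those not consumed by time $t$, including those not yet created. Let $L_i(t)$ count those created after time $t$. We prove by induction on $i$ that, for all real $t$,
$$A_i(t)\le2^{(t_i-t)/c}.\tag{4}$$

Put $g(t)=2^{(s_i-t)/c}$, so that $g(0)\ge n$. We first show that $L_i(t)\le g(t)$. This is clear for $i=0$. For $i>0$, a piece created after time $t$ comes from a cluster formed after time $t-\ell$. Each such cluster contains a level-$(i-1)$ piece counted by $A_{i-1}(t-\ell)$, and it creates at most $d_{i-1}^{c_0}\le D_{i-1}$ pieces. By induction,
$$L_i(t)\le D_{i-1}A_{i-1}(t-\ell)\le g(t).$$

Let $q=2^{\tau_i/c}$. Then $q\le D_i^{\kappa/2}$, and thus $D_i^{-\kappa}\le1/(2q)$ for large $n$. The attempt that starts at time $j\tau_i$ gives
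$$A_i((j+1)\tau_i)\le\frac{A_i(j\tau_i)}{2q}+L_i(j\tau_i).$$
We have $A_i(0)\le n\le g(0)$. If $A_i(j\tau_i)\le2q\,g(j\tau_i)$, then
$$A_i((j+1)\tau_i)\le2g(j\tau_i)=2q\,g((j+1)\tau_i).$$
So this bound holds at the start and at the end of every attempt. As $A_i$ is nonincreasing and at most $n$, it follows that
$$A_i(t)\le2q^2g(t)=2^{(t_i-t)/c}$$
for all $t$ up to the end of the last attempt.

The last attempt ends after time $t_i$. At that moment $A_i<1$, so $A_i=0$ from then on. This proves (4) and the claim. ∎

#### Part II: Finding independent sets

For each batch on a level $i<h$, we run the following two procedures.

**Serving the crowded nodes.** The centers of the batch have induced degree at most $D_i^{\mu/3}\le d_i^{1/3}$. Every crowded node $z$ chooses a set $A_z$ of $d_i$ clusters from $\Gamma(z)$. Apply Lemma 3.3 with $d=d_i$, $D=d_i^{1/3}$, and $\varepsilon=1/2$. The selected centers have induced degree less than 1, so they form an independent set.

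Record this set, and repeat with the crowded nodes whose sets $A_z$ have not yet been hit. Their number decreases by a factor $d_i^{\Omega(1)}$ each time. After $O(\log n/\log d_i)$ repetitions, every crowded node is within distance 4 of a recorded node.

**Serving the clusters with lists.** A listed node is not crowded, so it touches fewer than $d_i$ clusters of the batch. It is therefore adjacent to at most $d_i\cdot2M/d_i^4\le M/d_i^2$ entries of their lists. Apply Lemma 3.5, record the resulting independent set, and repeat with the clusters that it does not meet. After $O(\log n/\log d_i)$ repetitions, every cluster with a list contains a recorded node.

Each of the two procedures takes $O(\log n)$ rounds. We run them for all batches simultaneously, using the trees built in Part I. An edge lies in at most two cluster trees per level, and both procedures are low-bandwidth. An edge thus carries $O(h\sqrt{\log n}\log\log n)=O(\log n)$ bits per round.

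**The last level.** The centers of a batch on level $h$ have induced degree at most $D_h^{\mu/3}<\log^{1/3}n$. Linial's algorithm [Lin92] properly colors a graph of maximum degree $\Delta$ with $O(\Delta^2)$ colors in $O(\log^*n)$ CONGEST rounds. We run it on the centers of each of these disjoint batches and record every color class.

Let $F$ be the union of all recorded sets.

**Claim 3.10.** *Every node is within distance 6 of $F$.*

*Proof.* Let $i$ be the last level on which the node $v$ belongs to a piece. By Claim 3.9, this piece is merged into a cluster $C$ of some batch.

If $i=h$, the center of $C$ is in $F$ and is within distance 3 of $v$. If $i<h$ and $v\in N[Z]$, then $v$ is within distance $1+4$ of $F$. Otherwise, $v\in U$. Since $v$ does not enter level $i+1$, the cluster $C$ obtained a list. It therefore contains a node of $F$, and any two nodes of $C$ are within distance 6. ∎

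#### Part III: Combining the sets

Label each recorded set by a pair $(j_1,j_2)$. The first coordinate specifies the batch and the procedure; the fixed schedule of Part I provides a common numbering. The second specifies the repetition or the color. Each coordinate takes $O(\log n)$ values. Every node of $F$ adopts the label of one recorded set that contains it. Since the recorded sets are independent, adjacent nodes have different labels.

We now use the digit-by-digit elimination of [AGLP89, SEW13]. Go through the values of $j_1$ in increasing order, one per round. A node survives unless it has a surviving neighbor with a smaller first coordinate. Afterwards, adjacent survivors have the same first coordinate, and every eliminated node is adjacent to a survivor. Repeat this among the survivors with the second coordinate.

The nodes that survive both passes form an independent set $I$, and every node of $F$ is within distance 2 of $I$. By Claim 3.10, $I$ is an 8-ruling set. Each of the three parts takes $O(\log n)$ rounds, which proves Theorem 1.1. ∎

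## 4 Conclusions

For every constant $\beta\ge8$, the deterministic complexity of $\beta$-ruling sets is now known up to a factor $O(\log\log n)$, with or without a bound on the message size. Closing this gap remains open. The constants hidden in our running time are large, and we have not tried to optimize them.

Our result does not cover $\beta\le7$. Six of the eight hops come from the diameter of a merged cluster, and two come from combining the recorded sets. A more careful construction may save some of them. The cases $\beta=2$ and $\beta=1$ appear to need further ideas, because we use the additional distance to absorb the polynomial loss of the rounding.
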